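# Malliavin measures and the universality of Ising phase boundaries

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kontsevich and Suhov proposed that phase boundaries of critical two-dimensional Gibbs fields are governed by Malliavin measures. We prove this, in the whole plane, for all weak short-range perturbations of the Ising model that are invariant under lattice translations and quarter turns. The perturbation has fixed strength and need not be planar, ferromagnetic or symmetric under the spin flip. After the temperature and the magnetic field are adjusted, the Gibbs measure is unique, its spin correlations have the Ising scaling limit, and its phase boundaries converge to CLE₃.

**Table of Contents**

1. Introduction
2. Perturbed Ising models
3. Boundary conditions as magnetic fields
4. The two relevant fields
5. Renormalisation
6. End of proof of Theorem 1
7. Applications to statistical physics

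References

## 1. Introduction

This paper is about the curves that separate the phases in a Gibbs field of spins $\sigma_x=\pm1$, $x\in\mathbb Z^2$, with formal weight
$$\exp\Big(\beta\sum_{x\sim y}\sigma_x\sigma_y+h\sum_x\sigma_x+\sum_XW_X(\sigma)\Big).\tag{1.1}$$
Here $W$ is a small many-body interaction. In chapter 6 of [KS], Kontsevich and Suhov predicted that at a critical point such curves are described by conformally covariant measures on loops. These measures are now known to exist [KW], [Z] and to be unique [BJ]. For $W=0$ the curves converge to the conformal loop ensemble CLE₃ [BH], by a proof that rests on exact solvability. We show that the same limit appears on a whole surface of codimension two,
$$W\mapsto\big(\beta(W),h(W)\big).\tag{1.2}$$

The result is stated in chapter 2. Chapters 3 and 4 treat the unperturbed model. We show that an arbitrary boundary condition can be imitated by weak magnetic fields, and deduce that the spin and the energy are the only relevant symmetric perturbations. In chapter 5 all other perturbations are removed, one scale at a time, by resampling a sparse random family of boxes. This couples (1.1) with the critical Ising model. In chapter 6 we check that the coupling preserves correlations and phase boundaries. Chapter 7 contains applications.

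The sign $\Box$ closes a proof, and $\blacksquare$ closes a definition or a remark.

## 2. Perturbed Ising models

### 2.1. Potentials and phase boundaries

A *potential* is a family $W=(W_X)$, indexed by finite non-empty sets $X\subset\mathbb Z^2$, where $W_X$ is a function of the spins in $X$. It is *symmetric* if it is covariant under translations and under the rotation by $\pi/2$. We write $\|\cdot\|$ for the supremum norm and put
$$\|W\|_*=\sum_{X\ni0}e^{t(X)}\|W_X\|,$$
where $t(X)$ is the least cardinality of a connected set containing $X$. This norm is finite for all potentials of finite range.

A *contour*, or phase boundary, is a maximal oriented path of the dual lattice with $+$ on its left and $-$ on its right. It turns left whenever there is a choice.

**Definition 2.1.** Two collections of curves are *$\epsilon$-close* if there is a partial one-to-one matching between them with two properties. Matched curves are loops at uniform distance at most $\epsilon$, up to reparametrisation. Every curve of diameter greater than $\epsilon$ that meets the disk $\{|z|\le1/\epsilon\}$ is matched.

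Random collections *converge* if, for each $\epsilon$, they can be coupled with the limit so as to be $\epsilon$-close to it with probability tending to one. $\blacksquare$

Let $\mathbf P$ be the Gibbs measure for $W=0$, $h=0$, $\beta=\beta_c=\frac12\log(1+\sqrt2)$, and let $\mathbf E$ be its expectation.

### 2.2. The main theorem

**Theorem 1.** *There exist $\delta_*>0$ and real analytic functions $\beta(W)$, $h(W)$ on the ball $\|W\|_*<\delta_*$ of real symmetric potentials, with $\beta(0)=\beta_c$ and $h(0)=0$, such that the following holds for (1.1) with $\beta=\beta(W)$, $h=h(W)$.*

*(i) There is exactly one Gibbs measure $\mu$.*

*(ii) There is $Z=Z(W)>0$ such that, for distinct $\xi_1,\dots,\xi_n\in\mathbb R^2$ and $x_i=\lfloor L\xi_i\rfloor$,*
$$\mu\Big(\prod_{i=1}^n\big(\sigma_{x_i}-\mu(\sigma_0)\big)\Big)=Z^n\,\mathbf E\prod_{i=1}^n\sigma_{x_i}+o(L^{-n/8}),\qquad L\to\infty.\tag{2.1}$$

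*(iii) The collection of all contours under $\mu$, scaled by $1/L$, converges to the whole-plane nested* CLE₃.

*If $W$ is even under $\sigma\mapsto-\sigma$, then $h(W)=0$.*

For weak finite-range even perturbations, the scaling limit of the energy correlations was found by Giuliani, Greenblatt and Mastropietro [GGM], using fermionic renormalisation. For finite-range ferromagnets, boundary spin correlations are asymptotically Pfaffian [ADTW]. Interfaces under perturbations that vanish with the mesh are studied in [P], [F], [O1]. FK interfaces with weak nearest-neighbour bond disorder of fixed strength are treated in [O2].

The results at fixed strength just listed all keep the spin-flip symmetry. For even $W$, parts of Theorem 1 may overlap with other recent work. I know of no earlier result of this kind without that symmetry, or on the full loop ensemble of a non-planar Ising model.

### 2.3. A reminder on the critical Ising model

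Let $\Lambda_r(x)=x+[-r,r]^2\cap\mathbb Z^2$, $\Lambda_r=\Lambda_r(0)$ and $\partial\Lambda_r=\Lambda_r\setminus\Lambda_{r-1}$. We use freely the FK representation, the FKG and Ginibre inequalities, and reflection positivity. We also need the following results.

**(F1)** [DHN]. Let $R\ge2r$. In the critical FK model with any boundary condition, an open path crosses $\Lambda_R\setminus\Lambda_r$ with probability at most $\min\{1-c,\,C(r/R)^c\}$.

**(F2)** [DSS]. In a finite ferromagnetic Ising model, for any field $g$, any field $b$ with values in $[0,\infty]$ and any site $o$,
$$\langle\sigma_o\rangle_{g+b}-\langle\sigma_o\rangle_{g-b}\le\langle\sigma_o\rangle_b-\langle\sigma_o\rangle_{-b}.$$

**(F3)** [CHI1]. Locally uniformly in distinct points $x_1,\dots,x_n\in\mathbb C$, one has $L^{n/8}\mathbf E\prod\sigma_{\lfloor Lx_i\rfloor}\to\mathcal C^nG(x)$. Here $\mathcal C>0$, $G\ge0$ and
$$G(x)^2=\sum_{\substack{\alpha\in\{\pm1\}^n\\ \sum\alpha_i=0}}w_\alpha(x),\qquad w_\alpha(x)=2^{-n/2}\prod_{i<j}|x_i-x_j|^{\alpha_i\alpha_j/2}.\tag{2.2}$$
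Also $\mathbf E\sigma_x\sigma_y\le C(1+|x-y|)^{-1/4}$. Higher correlations are bounded by the sum over pairings of products of two-point functions [N].

**(F4)** [CHI1], [HS]. Put $\varepsilon_x=\frac12\sum_{y\sim x}(\sigma_x\sigma_y-1/\sqrt2)$, so that $\mathbf E\varepsilon_x=0$. With $+$ spins on $\partial\Lambda_r$, the means of $\sigma_0$ and $\varepsilon_0$ are positive and of exact orders $r^{-1/8}$ and $r^{-1}$.

**(F5)** [CHI2, Theorem 1.3]. Let discrete domains converge, in the Carathéodory sense, to a bounded doubly connected domain. Let their boundary conditions converge to one made of finitely many non-degenerate $+$ and $-$ arcs. Then the ratio of the partition functions before and after flipping one boundary component has a limit, which depends only on the limiting data.

**(F6)** [CJN]. For every $\epsilon>0$ there is $N$ such that the following holds for large $\rho$. In the critical FK model in a $3\rho\times\rho$ rectangle with free boundary condition, with probability at least $1-\epsilon$, the short sides are joined by a chain of at most $N$ clusters. Consecutive clusters are adjacent, and each has at least $\rho^{15/8}/N$ sites.

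**(F7)** [BH]. In a Jordan domain with $+$ boundary condition, the contours converge to nested CLE₃. By (3.1) below, the contours under $\mathbf P$ then converge to the whole-plane nested CLE₃ of [KW]. This ensemble is scale invariant. Its loops are simple and disjoint, and only finitely many of diameter greater than a given $\epsilon$ meet a given bounded set.

**(F8)** [Wu]. The alternating four-arm exponent is $21/8$. We use this in the following form. For all large $K$ and all $r\ge r(K)$, the $\mathbf P$-probability that contours cross $\Lambda_{Kr}\setminus\Lambda_{40r}$ at least four times is at most $K^{-5/2}$. (By [BH], the convention at diagonal contacts does not matter here.)

## 3. Boundary conditions as magnetic fields

### 3.1. A preliminary: comparison of conditional laws

We allow external fields with values in $[-\infty,\infty]$. A site with an infinite field is called *frozen*.

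**Lemma 3.1.** *Consider the critical Ising model in any field. Let $U_1,U_2$ be disjoint sets of unfrozen sites whose union has finite complement. Remove the frozen sites, and let $p$ be the probability that $U_1$ is joined to $U_2$ in the zero-field FK model with each $U_i$ wired. Then the conditional laws on $U_1$, given any two configurations on $U_2$, have mutual densities at most $\exp(8\,\mathrm{artanh}\,p)$.*

*Proof*: Let $F(\eta,\tau)$ be the logarithm of the partition function with $\eta$ on $U_1$ and $\tau$ on $U_2$. By FKG, the function $\eta\mapsto F(\eta,\tau)-F(\eta,-)$ is increasing, and its oscillation is at most
$$J=F(+,+)+F(-,-)-F(+,-)-F(-,+).$$
So the densities are at most $e^{2J}$.

Now collapse $U_1$ and $U_2$ to single spins. Their effective coupling is $J/4$. Add a field at the first spin which cancels its effective field. Then (F2) gives $\tanh(J/4)\le p$. $\Box$

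Let $f$ depend on the spins in $\Lambda_r$, and $g$ on those outside $\Lambda_{R-1}$, with $R\ge2r$. Lemma 3.1 and (F1) give
$$|\mathbf Efg-\mathbf Ef\,\mathbf Eg|\le C(r/R)^c\,\mathbf E|f|\,\mathbf E|g|.\tag{3.1}$$

Denote by $\mathbf E_R$ the conditional expectation given the spins outside $\Lambda_{R-1}$, and set
$$S_r=r^{1/8}\,\mathbf E_r\sigma_0,\qquad T_r=r\,\mathbf E_r\varepsilon_0.$$
These functions are centred and invariant under quarter turns. For $R\ge r$ they satisfy
$$\mathbf E_RS_r=(r/R)^{1/8}S_R,\qquad\mathbf E_RT_r=(r/R)\,T_R.\tag{3.2}$$

**Lemma 3.2.** *For large $r$, one has $c\le\|S_r\|,\|T_r\|\le C$.*

*Proof*: By (F4) and monotonicity, only the upper bound for $T_r$ needs an argument. By Ginibre's inequality, $T_r$ is largest at the $+$ boundary condition, so $T_r\le C$. Since $\mathbf ET_r=0$, we get $\mathbf E|T_r|\le2C$. Now apply (3.1) to $T_{\lfloor r/2\rfloor}$ and use (3.2). $\Box$

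### 3.2. Approximation by fields

For a finitely supported real field $b$, let $\mathbf P^b$ be the probability measure proportional to $e^{\sum b_x\sigma_x}\mathbf P$. Given $\rho$, we call $\Lambda_\rho$ and $\mathbb Z^2\setminus\Lambda_{16\rho-1}$ the two *ends*.

**Proposition 1.** *For every $\epsilon>0$ there is $H$ such that the following holds for large $\rho$. The law of the spins on one end, given any configuration on the other, is within $\epsilon$ in total variation of a mixture of their laws under measures $\mathbf P^b$ with*
$$\operatorname{supp}b\subset\Lambda_{8\rho}\setminus\Lambda_{2\rho},\qquad|b|\le H\rho^{-15/8}.\tag{3.3}$$

*Proof*: We condition on the outer end and observe $\Lambda_\rho$. It is enough to obtain an error $C\epsilon$.

*Step 1: reduction to finitely many arcs.* Reveal all spins outside $\Lambda_{6\rho}$. Follow each contour from every point where it enters or leaves $\Lambda_{6\rho}$, revealing the spins along it. Stop when it leaves that box or comes next to $\Lambda_{4\rho}$. In the second case call the stopping point a *tip*.

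Let $V$ be the component of the origin in the unrevealed set. It is simply connected, and $\Lambda_{4\rho}\subset V\subset\Lambda_{6\rho}$. Its boundary spins change sign exactly at the tips. The conditional law in $V$ is the Ising measure with this boundary condition.

There is $N$ such that, with probability at least $1-\epsilon$, there are at most $N$ tips and their mutual distances are at least $\rho/N$. By Lemma 3.1 it suffices to check this under $\mathbf P$, where (F7) applies. A continuous function has only countably many local extreme values. By scale invariance, therefore, almost surely no limiting loop touches either of the two squares without crossing it. The limiting loops are simple and disjoint, so the tips converge to finitely many distinct points.

From now on $V$ is such a domain. Let $\varphi$ map the unit disk conformally onto $V$, with $\varphi(0)=0$. The $+$ and $-$ boundary arcs correspond to arcs $I$ of the unit circle. By Beurling's estimate their lengths are at least $c(N)$.

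*Step 2: fields near the boundary have little effect.* Fix a small $\theta$. The *collar* of $I$ is
$$\varphi\{w:\ |w|\ge1-2\theta,\ w/|w|\in I\},$$
drawn so that it is cut off from $V$ by a lattice path. For small $\theta$ the collars avoid $\Lambda_{2\rho}$.

Let $b$ be a field that is non-negative on the collars of $+$ arcs, non-positive on those of $-$ arcs, and zero elsewhere. Let $Q^b$ be the law on $\Lambda_\rho$ of the model in $V$ with this field. Let $Q^+$ be obtained by freezing only the collars of $+$ arcs to $+$, and define $Q^-$ similarly.

By FKG, both $dQ^b/dQ^-$ and $dQ^+/dQ^b$ are increasing. Hence
$$\operatorname{osc}\log\frac{dQ^b}{dQ^-}\le\operatorname{osc}\log\frac{dQ^+}{dQ^-}=\log\frac{Q^+(\text{all }+)}{Q^+(\text{all }-)}-\log\frac{Q^-(\text{all }+)}{Q^-(\text{all }-)}.\tag{3.4}$$
Each fraction on the right is a ratio of partition functions as in (F5), and is bounded above and below by Lemma 3.1.

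We claim that, for a suitable $\theta$, the right side of (3.4) is at most $\epsilon$ for all large $\rho$ and all $V$. Otherwise take counterexamples with $\theta\to0$ and with $\rho\to\infty$ sufficiently fast. Along a subsequence, the marked domains $V/\rho$ converge in the Carathéodory sense, with non-degenerate arcs. The domains that define $Q^+$ and $Q^-$ have the same marked limit. By (F5), the right side of (3.4) tends to zero, a contradiction.

Fix this $\theta$. Then $Q^b$ is within $C\epsilon$ of $Q^0$ for all $b$ as above.

*Step 3: strong fields hide the boundary.* Let $I^\gamma$ be the arc $I$ shortened by $\gamma$ at both ends. (If there are no tips, cut the circle at an arbitrary point.) Put
$$D_I=\varphi\{1-\theta\le|w|\le1-\tfrac\theta2,\ \tfrac w{|w|}\in I^{2\gamma}\},\qquad D_I'=\varphi\{1-\tfrac{3\theta}2<|w|<1-\tfrac\theta4,\ \tfrac w{|w|}\in I^{\gamma}\}.$$
Take $b=\pm H\rho^{-15/8}$ on $D_I'$, with the sign of $I$, and $b=0$ elsewhere. By Koebe's distortion theorem, the geometric bounds below are uniform in $V$.

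First suppose that each $D_I$ is frozen to the sign of $I$. Apply Lemma 3.1 with $U_1=\Lambda_\rho$ and with $U_2$ the set of unfrozen sites outside $\varphi\{|w|<1-\theta/2\}$. A path from $U_1$ to $U_2$ must cross $\varphi\{|w|=1-3\theta/4\}$ in one of at most $N$ gaps. Each gap has diameter at most $C(\theta)\gamma\rho$ and lies at distance at least $c(\theta)\rho$ from $U_1\cup U_2$. By (F1), we can fix $\gamma$ so that $p\le\epsilon$. Thus, with the sets $D_I$ frozen, the model in $V$ and the model in the plane have laws on $\Lambda_\rho$ within $C\epsilon$ of each other.

It remains to show that the freezing changes little when $H$ is large. Let $I$ be a $+$ arc. Choose boundedly many small rectangles in $D_I'\setminus D_I$, of aspect ratio 3, whose long crossings together surround $D_I$. Choose them so that each lies in the middle half of a square contained in $D_I'$.

With $+$ boundary condition on such a square, the FK configuration in the rectangle dominates the one in (F6). Given the FK configuration, a cluster with $n$ sites has sign $-$ with probability at most $\exp(-2Hn\rho^{-15/8})$. So the rectangle has a $+$ crossing with probability tending to one as $H\to\infty$, uniformly in large $\rho$. By Lemma 3.1 this remains true for every boundary condition on the square.

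Hence, for large $H$, a $+$ circuit in $D_I'$ surrounds $D_I$ with probability at least $1-\epsilon/N$, whatever the spins outside $D_I'$. Couple the frozen and unfrozen measures monotonically, exploring the $-$ clusters attached to $D_I$ in the lower configuration. When the circuit exists, the two samples can be made equal outside $D_I'$. The $-$ arcs are treated in the same way.

Therefore $Q^0$ is within $C\epsilon$ of the law of $\Lambda_\rho$ under $\mathbf P^b$. Averaging over $V$ proves the assertion.

When the ends are exchanged, reveal $\Lambda_{4\rho}$, explore outwards to $\partial\Lambda_{6\rho}$, and take $\varphi(0)=\infty$. The domains to which (F5) is applied are again bounded and doubly connected, and the rest of the proof is unchanged. $\Box$

### 3.3. Approximation by polynomials

Write $\sigma_x=\prod\sigma_{x_i}$ for a finite set $x$. Functions on the outer end will depend only on $\partial\Lambda_{16\rho}$.

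**Lemma 3.3.** *For every $\epsilon\in(0,1)$ there is $N$ such that the following holds for large $\rho$. To each function $f$ on either end one can assign a polynomial*
$$p_f=\sum_xc_f(x)\,\rho^{|x|/8}\sigma_x,\qquad\sum_x|c_f(x)|\le N\,\mathbf E|f|.$$
*Here $x$ runs over sets of at most $N$ points of $\Lambda_{8\rho}\setminus\Lambda_{2\rho}$ at mutual distances at least $\rho/N$. The assignment is linear, commutes with the spin flip, and satisfies*
$$\mathbf E|p_f|\le2\,\mathbf E|f|,\qquad\mathbf E\big|\mathbf E[f-p_f\mid\text{the other end}]\big|\le\epsilon\,\mathbf E|f|.$$

*Proof*: Let $b$ satisfy (3.3). By (F3), the moments of $\sum b_x\sigma_x$ are bounded by those of a Gaussian variable of variance $CH^2$. So the exponential series for $d\mathbf P^b/d\mathbf P$ converges in $L^2$, uniformly in $b$ and $\rho$.

In each of its terms, delete the monomials having two points at distance less than $\rho/N$. The pairing bound and the local square integrability of $|x|^{-1/4}$ show that the deleted part tends to zero in $L^2$ as $N\to\infty$, uniformly in large $\rho$. Thus $d\mathbf P^b/d\mathbf P$ is as close as we wish, in $L^1$, to a polynomial of the required form.

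Proposition 1 now gives $p_f$ when $f$ is the normalised indicator of a configuration. Extend by linearity, and average over the spin flip. $\Box$

## 4. The two relevant fields

### 4.1. An expansion of spin correlations

**Lemma 4.1.** *There are continuous functions $g_1,g_2,g_1',g_2'$ of finite configurations in $\mathbb C\setminus\{0\}$ such that, as $t\downarrow0$ and locally uniformly in $x,y$,*
$$\frac14\sum_{\omega^4=1}t^{|x|/8}G(\omega tx,y)=G(x)G(y)+t^{1/8}g_1(x)g_1'(y)+t\,g_2(x)g_2'(y)+O(t^{17/8}).\tag{4.1}$$
*The function $g_1$ vanishes when $|x|$ is even, and $g_2$ vanishes when $|x|$ is odd.*

*Proof*: Put $y_k=1/\bar z_k$ and $\mathcal K(x,z)=G(x,y)\prod|z_k|^{-1/4}$. For complex $t$, formula (2.2) gives
$$|t|^{|x|/4}\mathcal K(tx,z)^2=\sum_q|t|^{q^2/4}\sum_{\sum\alpha=\sum\nu=q}w_\alpha(x)w_\nu(z)\prod_{i,k}|1-tx_i\bar z_k|^{-\alpha_i\nu_k/2}.\tag{4.2}$$
Let $\Sigma_q(x)$ be the sum of $w_\alpha(x)$ over $\sum\alpha_i=q$. If $|x|$ and $|z|$ have different parities, (4.2) vanishes.

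If both are odd, (4.2) equals
$$2|t|^{1/4}\Sigma_1(x)\Sigma_1(z)\big(1+\operatorname{Re}(tB)+O(|t|^2)\big)$$
for some $B=B(x,z)$. Take the square root and average over $\omega$. The linear term disappears, and (4.1) follows.

If both are even, put
$$a(x)=\frac{\Sigma_2(x)}{\Sigma_0(x)},\qquad d(x)=\frac1{\Sigma_0(x)}\sum_{\sum\alpha=0}w_\alpha(x)\Big|\sum_i\alpha_ix_i\Big|^2.$$
Use the symmetry $\alpha\mapsto-\alpha$ in the term $q=0$. Then (4.2) equals $G(x)^2G(z)^2$ times
$$1+2|t|\,a(x)a(z)+\tfrac1{16}|t|^2d(x)d(z)+|t|\operatorname{Re}(tB)+\operatorname{Re}(t^2B')+O(|t|^3).$$
For $t>0$, the averaged square root of (4.2) is therefore
$$G(x)G(z)\Big(1+t\,a(x)a(z)+\frac{t^2}{32}\big[d(x)d(z)-16\,a(x)^2a(z)^2\big]\Big)+O(t^3).\tag{4.3}$$
It remains to prove that $d=4a^2$.

By reflection positivity and the Möbius covariance of (2.2), the kernel $\mathcal K$ is positive semidefinite on configurations in the unit disk. By (4.2),
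$$t^{|x|/8}\mathcal K(tx,z)=t^{(|x|+|z|)/16}\mathcal K(\sqrt t\,x,\sqrt t\,z),$$
and $\mathcal K$ is invariant under simultaneous rotation. So the kernel (4.3) is positive semidefinite.

Suppose $a^2$ were not a linear combination of $1,a,d$ on the set of all even configurations. Then some finitely supported signed measure would annihilate $G$, $Ga$ and $Gd$, but not $Ga^2$. The quadratic form (4.3) would be negative on this measure for small $t$, which is impossible.

The functions $a$ and $d$ are homogeneous of degrees 1 and 2, so $a^2$ must be a constant multiple of $d$. For $x=\{\xi,-\xi\}$ one finds $a=|\xi|$ and $d=4|\xi|^2$. $\Box$

### 4.2. Conditional expectations of arbitrary local functions

**Proposition 2.** *There is an absolute constant $C$ with the following property. Let $\kappa$ be a power of 16, let $r\ge r(\kappa)$, and put $R=\kappa r$. On the space of functions $f$ of the spins in $\Lambda_r$ that are invariant under quarter turns, there are real linear functionals $\ell_1,\ell_2$ with*
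$$|\ell_1(f)|\le C\kappa^{-1/8}\|f\|,\qquad|\ell_2(f)|\le C\kappa^{-1}\|f\|,$$
$$\big\|\mathbf E_Rf-\mathbf Ef-\ell_1(f)S_R-\ell_2(f)T_R\big\|\le C\kappa^{-17/8}\|f\|.\tag{4.4}$$
*Moreover, $\ell_1$ vanishes on even functions and $\ell_2$ on odd ones.*

*Proof*: We may assume that $\kappa$ is large and $\|f\|\le1$. Use Lemma 3.3 with $\epsilon=16^{-6}$, so that $N$ is an absolute constant. Let $j$ be the largest integer with $16^{2j+1}\le\kappa$. Then $\epsilon^j\le C\kappa^{-3}$.

Put $f_0=f$. For $i<j$, let $p_i$ be the polynomial assigned to $f_i$ at $\rho=16^ir$, and set $f_{i+1}=\mathbf E_{16\rho}(f_i-p_i)$. Then $\mathbf E|f_i|\le\epsilon^i$.

Fix a configuration $\tau$ on $\partial\Lambda_R$, and let $g=\mathbf 1_\tau/\mathbf P(\tau)$. Apply the same procedure to $g$, going inwards with $\rho=R/16^{i'+1}$, $i'<j$. This gives polynomials $q_{i'}$ and a remainder of $L^1$ norm at most $\epsilon^j$.

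Let $\bar p_i$ be the average of $p_i$ over quarter turns. Estimating both remainders by (3.1), we obtain
$$\mathbf E_Rf(\tau)=\mathbf Efg=\sum_{i,i'<j}\mathbf E\,\bar p_i\,q_{i'}+O(\kappa^{-3}).$$

Apply (F3) and (4.1) to each term, with $t=16^{i+i'+1}/\kappa$. The lattice errors are at most $\kappa^{-3}$ once $r\ge r(\kappa)$. The errors from (4.1) add up to at most
$$C\sum_{i,i'}\epsilon^{i+i'}\big(16^{i+i'+1}/\kappa\big)^{17/8}\le C\kappa^{-17/8}.$$
Each of the three main terms factorises into a sum over $i$ and a sum over $i'$, and all these sums are bounded. In the first term the factors are $\mathbf Ef+O(\kappa^{-3})$ and $1+O(\kappa^{-3})$. Hence
$$\mathbf E_Rf=\mathbf Ef+\kappa^{-1/8}\lambda_1(f)\,u_1+\kappa^{-1}\lambda_2(f)\,u_2+O(\kappa^{-17/8}).\tag{4.5}$$
Here the functionals $\lambda_1,\lambda_2$ and the functions $u_1(\tau),u_2(\tau)$ are bounded by absolute constants, and $\lambda_1,\lambda_2$ have the stated parities.

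Take $f=S_r$ in (4.5). By (3.2), $S_R=\lambda_1(S_r)u_1+O(\kappa^{-2})$. Lemma 3.2 then gives $|\lambda_1(S_r)|\ge c$. Likewise $T_R=\lambda_2(T_r)u_2+O(\kappa^{-9/8})$ and $|\lambda_2(T_r)|\ge c$. Solving for $u_1,u_2$ and substituting in (4.5) proves (4.4). $\Box$

The next chapter depends on the inequality $17/8>2$.

## 5. Renormalisation

We use several ideas of other authors. That a change of variables removes a "redundant" perturbation goes back to Wegner [We]. Flow equations for potentials were analysed by Brydges and Kennedy [BK]. Short-time preservation of the Gibbs property under spin dynamics was proved in [EFHR]. The division into small and large sets follows Brydges and Yau [BY].

### 5.1. A flow of potentials

**5.1.1. Norms.** From now on, a *Gibbs measure for $\Phi$* means a Gibbs measure for (1.1) with $\beta=\beta_c$, $h=0$, $W=\Phi$. In this section potentials may be complex and need not be symmetric.

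Let $n_R(X)$ be the least number of boxes $\Lambda_R(y)$ that cover $X$ and have a connected intersection graph. Let $A=(A_x)$ be a family of functions, where $A_x$ depends on the spins in $\Lambda_R(x)$. Put
$$\|\Phi\|_{R,a}=\sup_y\sum_{X\cap\Lambda_R(y)\ne\emptyset}e^{a\,n_R(X)}\|\Phi_X\|,\qquad\|\Phi\|_R=\|\Phi\|_{R,1},\qquad|A|=\sup_y\sum_{x\in\Lambda_R(y)}\|A_x\|.$$
Let $\Gamma_x(\sigma,d\sigma')$ be the kernel that resamples $\Lambda_{R-1}(x)$ from the critical Ising conditional law. Let $\widehat A$ be the potential with the term $\Gamma_xA_x-A_x$ on $\Lambda_R(x)$.

**5.1.2. The effect of resampling.**

**Proposition 3.** *There are absolute constants $c_0,C$ and, for each $R$, a holomorphic map $\mathcal N(\Phi,A)$, defined for $\|\Phi\|_{R,3},|A|<c_0$ and with values in potentials, such that*
$$\|\mathcal N(\Phi,A)\|_R\le C|A|\big(\|\Phi\|_{R,3}+|A|\big).\tag{5.1}$$
*It commutes with lattice symmetries, the spin flip and complex conjugation. It vanishes if $\Phi=0$ and all $A_x$ are constant. The term $\mathcal N_Y$ depends only on the $\Phi_X$ with $X\subset Y$ and the $A_x$ with $\Lambda_R(x)\subset Y$.*

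*Put $\Phi'=\Phi+\widehat A+\mathcal N(\Phi,A)$. If $\Phi$ is real, $A\ge0$, and $\mu$ is a Gibbs measure for $\Phi$, then there is a Gibbs measure $\mu'$ for $\Phi'$ with the following properties.*

*(a) One can couple $\sigma\sim\mu$, $\sigma'\sim\mu'$ and a random set $\Xi\subset\mathbb Z^2$ so that $\sigma=\sigma'$ outside $\bigcup_{x\in\Xi}\Lambda_R(x)$. The events $\{x\in\Xi\}$ are independent, have probabilities at most $e^2\|A_x\|$, and are jointly independent of $\sigma'$.*

*(b) Let $F\subset\mathbb Z^2$ be finite. Let $(\widetilde\Phi,\widetilde A)$ be another pair in the domain of $\mathcal N$, which differs from $(\Phi,A)$ only in terms with $X\cap F\neq\emptyset$ or $x\in F$. Then*
$$\mu\Big(\exp\sum_X(\widetilde\Phi_X-\Phi_X)\Big)=\mu'\Big(\exp\sum_X(\widetilde\Phi'_X-\Phi'_X)\Big).$$

*Proof*: Write $\Delta\Phi_X=\Phi_X(\sigma')-\Phi_X(\sigma)$. Consider the system, with $\Phi(0)=\Phi$,
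$$\frac{d\Phi_Y}{dt}(\sigma)=\widehat A_Y(\sigma)+\sum_x\sum_{m\ge1}\frac1{m!}\sum_{X_1,\dots,X_m}\int\Gamma_x(\sigma,d\sigma')\,A_x(\sigma')\prod_{i=1}^m\Delta\Phi_{X_i}.\tag{5.2}$$
The sum is over sets $X_i$ that meet $\Lambda_R(x)$ and satisfy $\Lambda_R(x)\cup X_1\cup\dots\cup X_m=Y$. The equations for the subsets $Y$ of a fixed finite set form a closed finite-dimensional analytic system. We estimate such a subsystem, with bounds independent of that set.

Define
$$M_y(t)=\sum_{Y\cap\Lambda_R(y)\ne\emptyset}e^{(3-t)n_R(Y)}\|\Phi_Y(t)\|,\qquad M=\sup_yM_y.$$
Let $M_y^*$ be the same sum with an extra factor $n_R(Y)$. In (5.2) we have $n_R(Y)\le1+\sum n_R(X_i)$. Also, the sum of $\|A_x\|$ over the boxes $\Lambda_R(x)$ that meet a set $X$ is at most $4n_R(X)|A|$.

If $Y$ meets $\Lambda_R(y)$, then either $\Lambda_R(x)$ or some $X_i$ does. So the nonlinear terms contribute to the right derivative of $M_y$ at most
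$$4e^3|A|(e^{2M}-1)+8e^3|A|e^{2M}M_y^*.\tag{5.3}$$
The term $\widehat A$ contributes at most $8e^3|A|$, and the derivative of the weight contributes $-M_y^*$. While $M\le1$, and if $c_0$ is small, the last contribution absorbs the second term of (5.3). Hence
$$M(t)\le\|\Phi\|_{R,3}+C|A|<1,\qquad0\le t\le1.$$

So the solution exists on $[0,1]$. Define $\mathcal N$ as the time integral of the nonlinear terms, so that $\Phi'=\Phi(1)$. Repeating the count (5.3) with weight $e^{n}$, and using $ne^n\le e^{2n}$, gives (5.1). The other properties of $\mathcal N$ follow from (5.2) and this bound.

Next suppose that only finitely many $A_x$ are non-zero. Then $U_t=\sum_Y(\Phi_Y(t)-\Phi_Y)$ converges uniformly. Put $\nu_t=e^{U_t}\mu$, and write $\Delta V_t=\sum_X\Delta\Phi_X(t)$. The Gibbs property of $\mu$ gives
$$\nu_t(d\sigma)\,\Gamma_x(\sigma,d\sigma')\,e^{\Delta V_t}=\nu_t(d\sigma')\,\Gamma_x(\sigma',d\sigma).\tag{5.4}$$
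Summing (5.2) over $Y$ gives
$$\dot U_t(\sigma)=\sum_x\Big(\int\Gamma_x(\sigma,d\sigma')A_x(\sigma')e^{\Delta V_t}-A_x(\sigma)\Big).$$
Therefore, for every bounded $\psi$,
$$\frac d{dt}\nu_t(\psi)=\sum_x\nu_t\big(A_x(\Gamma_x\psi-\psi)\big).\tag{5.5}$$
In particular the total mass is conserved. So $\mu'=\nu_1$ is a probability measure, and it is Gibbs for $\Phi'$. The same computation applies to the complex measure $\exp\big(\sum_Y(\widetilde\Phi_Y(t)-\Phi_Y)\big)\mu$. Conservation of its mass is (b).

For (a), start from $\nu_1$ and let $t$ decrease from 1 to 0. Run the jump process with rate kernels
$$\Gamma_x(\sigma,d\sigma')\,A_x(\sigma')\,e^{\Delta V_t}.$$
By (5.4) and (5.5), its law at time $t$ is $\nu_t$. Since $|\Delta V_t|\le2$, the rate at $x$ is at most $e^2\|A_x\|$. We can thus build the process by thinning independent Poisson clocks of these rates, which are independent of the starting configuration. Let $\Xi$ be the set of sites whose clocks ring.

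For general $A$, restrict $A$ and $\widetilde A$ to larger and larger finite sets, and take a weak limit point of the couplings. Each term $\Phi'_Y$ or $\widetilde\Phi'_Y$ is eventually constant, and the tails are uniformly small by (5.1). Moreover, $\widetilde\Phi'_Y=\Phi'_Y$ unless $Y$ meets $F$. So the Gibbs property, (a) and (b) pass to the limit. $\Box$

### 5.2. One renormalisation step

We choose three constants, in this order: a large power $K$ of 16, a large even integer $r_0$, and a small $\delta>0$. Constants $C$ are absolute, while $C'$ may depend on $K$ and $r_0$. Put
$$r_k=K^kr_0,\qquad\delta_k=2^{-k}\delta,$$
and let $s$ be a power of 16 with $20\log K\le s\le320\log K$. In this section $r=r_k$ and $R=r_{k+1}$.

**5.2.1. Small and large sets.** Walk around a spanning tree of a cover of $X$ by $r$-boxes, and keep every $(K/2)$-th centre. This shows that
$$n_R(X)\le1+4n_r(X)/K.\tag{5.6}$$
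Call $X$ *small* if $n_r(X)\le s/2$, and *large* otherwise. A small set containing 0 lies in $\Lambda_{sr}$. Since $K^2$ boxes of radius $r$ cover one of radius $R$, (5.6) gives
$$\|\Psi\|_{R,3}\le e^3K^2\|\Psi\|_r,\qquad\|\Psi^{\rm large}\|_R\le e^3K^{-3}\|\Psi\|_r.\tag{5.7}$$

For a symmetric potential $\Psi$, put
$$f_\Psi=\sum_{X\ni0,\ X\text{ small}}\Psi_X/|X|.$$
This function is invariant under quarter turns, and $\|f_\Psi\|\le r^{-2}\|\Psi\|_r$. Its translates add up to the small part of $\Psi$.

**5.2.2. The map.** For a function $g$ on $\Lambda_r$, let $[g]_r$ be the potential formed by the translates of $g$, attached to the boxes $\Lambda_r(x)$. Then $\|[g]_r\|_r\le Cr^2\|g\|$.

A *state* at scale $r$ is a triple $(u,v,\Psi)$ of two numbers and a symmetric potential. It represents the potential
$$\Phi=r^{-2}[uS_r+vT_r]_r+\Psi.$$
Apply Proposition 3, taking for $A_x$ the translate by $x$ of
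$$f+C_1\delta_kr^{-2},\qquad f=r^{-2}(uS_r+vT_r)+f_\Psi.$$
The constant $C_1$ is fixed in section 5.3. It does not affect $\widehat A$.

After regrouping terms, $\Phi'$ becomes $\Psi^{\rm large}+[\mathbf E_Rf]_R+\mathcal N$. Regrouping terms and deleting constants do not change Gibbs measures. Now use (3.2), and apply Proposition 2 to $f_\Psi$ with inner radius $sr$ and $\kappa=K/s$. We find that $\Phi'$ has the same Gibbs measures as the potential represented, at scale $R$, by
$$u'=K^{15/8}u+R^2\ell_1(f_\Psi),\qquad v'=Kv+R^2\ell_2(f_\Psi),\qquad\Psi'=\mathcal L_k\Psi+\mathcal N_k(u,v,\Psi).\tag{5.8}$$
Here $\mathcal L_k\Psi$ is $\Psi^{\rm large}$ plus the potential formed by the remainder in (4.4). For large $K$,
$$\|\mathcal L_k\|\le e^3K^{-3}+CK^2(s/K)^{17/8}\le\tfrac18.\tag{5.9}$$
Also $R^2|\ell_i(f_\Psi)|\le D\|\Psi\|_r$, where $D=CK^2$.

**5.2.3. The initial step.** The model (1.1) is the perturbation of the critical one by $W$ and by the translates of
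$$f=h\sigma_0+(\beta-\beta_c)\varepsilon_0.$$
As in (5.7), $\|W\|_{r_0,3}\le C'\|W\|_*$. Apply Proposition 3 with $R=r_0$, taking for $A_x$ the translates of $f+C_1\delta$. We obtain the state
$$u_0=r_0^{15/8}h,\qquad v_0=r_0(\beta-\beta_c),\qquad\Psi_0=W+\mathcal N_{-1}(u_0,v_0,W).\tag{5.10}$$

### 5.3. The critical surface

We look for a solution of (5.8) and (5.10) in the Banach space of sequences of complex states, with norm
$$\sup_k\,2^k\max\big\{|u_k|/D,\ |v_k|/D,\ \|\Psi_k\|_{r_k}\big\}.$$
Fix $C_1=C_1(K)$ so that all $A_x$ are non-negative for real sequences of norm at most $\delta$. Write the equations as a fixed point problem:
$$u_k=K^{-15/8}\big(u_{k+1}-r_{k+1}^2\ell_1(f_{\Psi_k})\big),\qquad v_k=K^{-1}\big(v_{k+1}-r_{k+1}^2\ell_2(f_{\Psi_k})\big),$$
$$\Psi_0=W+\mathcal N_{-1},\qquad\Psi_{k+1}=\mathcal L_k\Psi_k+\mathcal N_k.$$

The linear part has norm at most $1/4$. Choose $\delta_*$ so that $\|W\|_*<\delta_*$ implies $\|W\|_{r_0,3}\le\delta/2$. On the ball of radius $2\delta$, (5.1) and (5.7) give $\|\mathcal N_k\|_{r_{k+1}}\le C'\delta_k^2$. By Cauchy's estimate, the nonlinear part is $C'\delta$-Lipschitz on the ball of radius $\delta$.

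For small $\delta$ we thus have a contraction of this ball. Its fixed point is holomorphic in $W$, is real for real $W$, and is zero for $W=0$. For even $W$ it is invariant under the spin flip, so $u_0=0$. Formula (5.10) now defines $\beta(W)$ and $h(W)$.

Let $\mu$ be any Gibbs measure for (1.1) with these parameters. Proposition 3 produces successive Gibbs measures $\mu_k$ for the potentials $\Phi_k$ represented by $(u_k,v_k,\Psi_k)$, and $\|\Phi_k\|_{r_k}\le C'\delta_k$.

The conditional law of $\mu_k$ in $\Lambda_{M'r_k}$ has density $\exp O(M'^2\delta_k)$ with respect to the critical conditional law. Use (3.1), and let first $k$ and then $M'$ tend to infinity. For each fixed $M$ we obtain
$$\|\mu_k-\mathbf P\|_{\rm TV}\to0\quad\text{on }\Lambda_{Mr_k},\qquad k\to\infty.\tag{5.11}$$

**Proposition 4.** *One can couple $\sigma\sim\mu$, $\sigma^*\sim\mathbf P$ and random sets $\Xi_k\subset\mathbb Z^2$, $k\ge0$, so that*
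$$\sigma=\sigma^*\quad\text{outside}\quad\bigcup_k\bigcup_{x\in\Xi_k}\Lambda_{r_k}(x).\tag{5.12}$$
*The events $\{x\in\Xi_k\}$ are independent, have probabilities at most $C'\delta_kr_k^{-2}$, and are jointly independent of $\sigma^*$.*

*Proof*: Sample from $\mu_n$, and apply the couplings of Proposition 3(a) in decreasing order of scale. Each new set $\Xi_k$ is independent of everything sampled before it. Take a weak limit point as $n\to\infty$, and use (5.11). A given site is covered by a box of level greater than $k$ with probability at most $C'\delta_k$, uniformly in $n$. So (5.12) holds in the limit. $\Box$

## 6. End of proof of Theorem 1

### 6.1. Uniqueness and correlations

**6.1.1. The flow of an observable.** An *observable at $x$* is a potential $O$ all of whose sets contain $x$. We identify it with the function $\sum_XO_X$. Let $f_O$ be the sum of its small terms.

Take observables $O^1,\dots,O^n$ at points $x_1,\dots,x_n$. In the step from $r=r_k$ to $R=r_{k+1}$, apply Proposition 3(b) with
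$$\widetilde\Phi=\Phi_k+\sum_iJ_iO^i,\qquad\widetilde A_{x_i}=A_{x_i}+J_if_{O^i},$$
where the $J_i$ are small complex numbers. At $J=0$, the derivative in $J_i$ of the exponent on the right side of (b) is $\mathbf Ef_{O^i}+(O^i)'$, where
$$O'=O^{\rm large}+(\Gamma_xf_O-\mathbf Ef_O)+\partial_J\mathcal N.\tag{6.1}$$
This is again an observable at $x$. By (5.6), $\|O^{\rm large}\|_R\le CK^{-5}\|O\|_r$. Cauchy's estimate on the disk $|J|\le\delta_k/\|O\|_r$ gives
$$\|\partial_J\mathcal N\|_R\le C'\delta_k\|O\|_r.$$

A mixed derivative of $\mathcal N_Y$ in several $J_i$ vanishes unless $Y$ contains the corresponding points. In that case $n_R(Y)\ge d/2R$, where $d=\min_{i\ne j}\|x_i-x_j\|_\infty$. We bound these derivatives by Cauchy's estimate with radii $c'/\|O^i\|_r$.

Multiply (b) by $\exp(-\sum J_im^i)$, with any constants $m^i$, and differentiate once in each $J_i$. This gives
$$\mu_k\Big(\prod_i(O^i-m^i)\Big)=\mu_{k+1}\Big(\prod_i\big((O^i)'+\mathbf Ef_{O^i}-m^i\big)\Big)+{\rm error},\tag{6.2}$$
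$$|{\rm error}|\le C_n'\,e^{-d/2R}\prod_i\big(\|O^i\|_r+|m^i|\big).$$
For $n=1$ there is no error. The same argument applies to the initial step. There we take $f_O=\sigma_0$ if $O=\sigma_0$, and $f_O=0$ for any other local function.

**6.1.2. Proof of (i).** Start from a local function, viewed as an observable at 0, and let $O_k$ be the resulting observable at scale $r_k$. By (3.1),
$$\|O_{k+1}\|_{r_{k+1}}\le\big(CK^{-5}+C(s/K)^c+C'\delta\big)\|O_k\|_{r_k}\le\tfrac12\|O_k\|_{r_k}.$$
By (6.2), the $\mu$-mean of the function is $\sum_k\mathbf Ef_{O_k}$. This does not depend on the Gibbs measure $\mu$. A Gibbs measure exists by compactness, so (i) is proved.

**6.1.3. Proof of (ii).** Start from $\sigma_0$. All $O_k$ are then covariant under quarter turns. Write
$$O_k=r_k^{-1/8}(Z_kS_{r_k}+Q_k),\qquad q_k=\|Q_k\|_{r_k},$$
where $Z_0=1$, $q_0\le C'\delta$, and $Z_{k+1}=Z_k+K^{1/8}\ell_1(f_{Q_k})$. By (3.2), (4.4) and (6.1),
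$$|Z_{k+1}-Z_k|\le C'q_k,\qquad q_{k+1}\le CK^{1/8}(s/K)\,q_k+C'\delta_k(|Z_k|+q_k).$$
For large $K$, the coefficient $CK^{1/8}s/K$ is at most $1/4$. By induction, $q_k\le C'\delta_k$ and $Z_k\to Z=1+O(\delta)>0$.

Put $m_k=\sum_{j\ge k}\mathbf Ef_{O_j}$, so that $m_0=\mu(\sigma_0)$. Since $\mathbf ES_r=0$, we have, uniformly in the configuration,
$$O_k-m_k=r_k^{-1/8}\big(ZS_{r_k}+o(1)\big).$$

Fix a small $\epsilon$, and choose $k$ with $\epsilon L/K<r_k\le\epsilon L$. Iterate (6.2) up to scale $r_k$. The errors add up to at most
$$C_n'\sum_{j\le k}r_j^{-n/8}e^{-cL/r_j}\le C_n''L^{-n/8}e^{-c/2\epsilon},$$
with constants depending on the $\xi_i$. By (5.11), the main term equals
$$Z^nr_k^{-n/8}\,\mathbf E\prod_iS_{r_k}^{(x_i)}+o(L^{-n/8}),$$
where $S^{(x)}_r$ is the translate of $S_r$ by $x$. The boxes $\Lambda_{r_k}(x_i)$ are disjoint. By the Markov property, the first summand is exactly $Z^n\mathbf E\prod\sigma_{x_i}$. Letting $L\to\infty$ and then $\epsilon\to0$ proves (2.1).

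### 6.2. Phase boundaries

We show that arbitrary changes of $\sigma^*$ inside the boxes of Proposition 4 move large contours only slightly. The changes are erased scale by scale, as in Gács's treatment of sparse errors [G].

**Definition 6.1.** We define two properties by induction on $k$.

A point $z\in r_k\mathbb Z^2$ is *$k$-bad* if $\Lambda_{r_k}(z)$ meets $\Xi_k$, or if $k\ge1$ and $\Lambda_{r_k}(z)$ contains a $(k-1)$-bad point that is not removable.

A $k$-bad point $y$ is *removable* if both of the following hold:

1. all $k$-bad points of $\Lambda_{3r_{k+1}}(y)$ lie in $\Lambda_{20r_k}(y)$;
2. the contours of $\sigma^*$ cross $\Lambda_{r_{k+1}}(y)\setminus\Lambda_{40r_k}(y)$ fewer than four times. $\blacksquare$

**Lemma 6.1.** *The supremum $p_k$ of the probabilities that a point is $k$-bad satisfies $p_k\le C'\delta_k$.*

*Proof*: By induction, whether $z$ is $k$-bad depends only on $\sigma^*$ and the sets $\Xi_j$ inside $\Lambda_{5r_k}(z)$. Use (3.1) and the independence in Proposition 4.

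Two points at distance greater than $20r_k$ are both $k$-bad with probability at most $Cp_k^2$. By (F8), a point is $k$-bad and violates condition 2 with probability at most $CK^{-5/2}p_k$. Hence
$$p_0\le C'\delta,\qquad p_{k+1}\le C'\delta_{k+1}+CK^4p_k^2+CK^{-1/2}p_k.$$
Take $K$ so large that $CK^{-1/2}\le1/8$, and then $\delta$ small. The bound follows by induction. $\Box$

**Lemma 6.2.** *Let $\sigma^0$ differ from $\sigma^*$ at finitely many sites, all covered by the boxes in (5.12). Then there are configurations $\sigma^k$ such that the sets $\mathcal D_k=\{\sigma^k\ne\sigma^*\}$ decrease and*
$$\mathcal D_k\subset\bigcup_{z\ k\text{-bad}}\Lambda_{10r_k}(z)\ \cup\ \bigcup_{j>k}\bigcup_{x\in\Xi_j}\Lambda_{r_j+5r_k}(x).\tag{6.3}$$
*The contours of $\sigma^0$ and $\sigma^k$ can be matched within distance $Cr_k$, apart from contours of diameter at most $Cr_k$.*

*Proof*: Inclusion (6.3) holds for $k=0$. Suppose it holds for $k$. Call a removable $k$-bad point $y$ *free* if $\Lambda_{r_{k+1}+2}(y)$ misses the second union in (6.3). Choose a maximal family of free points at mutual distances greater than $20r_k$. By condition 1, these distances exceed $3r_{k+1}$. Obtain $\sigma^{k+1}$ by restoring $\sigma^*$ in $\Lambda_{30r_k}(y)$ for each chosen $y$.

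We check (6.3) for $k+1$.

- The discrepancy near every free point has been erased.
- The box of a non-removable point lies in the box of a $(k+1)$-bad point.
- The box of a removable point that is not free lies in some $\Lambda_{r_j+5r_{k+1}}(x)$, with $x\in\Xi_j$ and $j>k$.
- For $j=k+1$, each box $\Lambda_{r_j+5r_{k+1}}(x)$ lies in the box of a $(k+1)$-bad point.

Around a chosen $y$, both $\sigma^k$ and $\sigma^{k+1}$ equal $\sigma^*$ in the annulus of condition 2. The number of crossings of that annulus is even, so it is 0 or 2. If it is 2, the two crossing strands are joined to each other inside $\Lambda_{r_{k+1}}(y)$, in both configurations.

So the change affects only loops contained in this box, and at most one arc, which is replaced by another arc in the box with the same endpoints. These boxes are disjoint. Hence the contours of $\sigma^k$ and $\sigma^{k+1}$ are matched within $3r_{k+1}$, apart from those of diameter at most $3r_{k+1}$. Summing over the scales completes the proof. $\Box$

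*Proof of (iii).* Use the coupling of Proposition 4. Fix $\epsilon,\epsilon'>0$. By (F7) there is $M$ such that, for large $L$ and with probability at least $1-\epsilon'$, all contours of $\sigma^*$ that meet $\Lambda_{2L/\epsilon}$ lie in $\Lambda_{ML/2}$.

Let $\sigma^0$ equal $\sigma$ in $\Lambda_{ML}$ and $\sigma^*$ elsewhere. Take the largest $k$ with $Cr_k\le\epsilon L$, where $C$ is the constant of Lemma 6.2. By Lemma 6.1 and Proposition 4, the right side of (6.3) meets $\Lambda_{ML}$ with probability at most
$$C'(1+ML/r_k)^2\delta_k.$$
This tends to zero as $L\to\infty$. Outside this event, $\sigma^k=\sigma^*$.

The contours of $\sigma^0$ are then matched with those of $\sigma^*$ within $\epsilon L$. Those that meet the disk of radius $L/\epsilon$ stay well inside $\Lambda_{ML}$, so they are contours of $\sigma$. Thus, after scaling, the contours of $\sigma$ and $\sigma^*$ are $\epsilon$-close with probability at least $1-\epsilon'-o(1)$. Now (F7) gives (iii), and Theorem 1 is proved. $\Box$

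## 7. Applications to statistical physics

### 7.1. The Malliavin measure

The intensity of the whole-plane nested CLE₃ is a multiple of the SLE₃ loop measure [KW], [ACSW]. This is the Malliavin measure with ${\rm c}=1/2$ on the sphere, in the scalar form (2.22) of [KS]; see [Z], [BJ]. Theorem 1 therefore gives the following case of the prediction in section 6.2 of [KS].

**Corollary 1.** *At every point of the surface (1.2), the limiting ensemble of phase boundaries is conformally invariant. Its rate measure is a multiple of the Malliavin measure with ${\rm c}=1/2$, and the multiple does not depend on $W$.*

### 7.2. Two examples

**7.2.1. Non-planar ferromagnets.** Let $J\ge0$ be a symmetric pair interaction of finite range. Consider the weight
$$\exp\beta\Big(\sum_{x\sim y}\sigma_x\sigma_y+\lambda\sum J_{xy}\sigma_x\sigma_y\Big).$$
For small $\lambda\ge0$, the equation $\beta=\beta(W)$ with $W=\beta\lambda J$ has a solution near $\beta_c$. At this value the Gibbs measure is unique, and the two-point function is not summable. By [ABF], it is the critical point of the model. So these ferromagnets converge to CLE₃ at their critical temperature.

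**7.2.2. Lattice gases.** Let $W_X=\lambda\prod_{x\in X}\sigma_x$ when $X$ consists of three corners of a face, and $W_X=0$ otherwise. This is a lattice gas with a three-body force and no particle–hole symmetry. For small $\lambda$, Theorem 1 gives a critical point at which density correlations decay like $|x|^{-1/4}$. The symmetry between particles and holes is restored in the scaling limit.

### 7.3. Concluding remarks

**Remark 7.1.** Smallness of $W$ is used essentially, and the proof gives no value for $\delta_*$. Invariance under quarter turns removes the term $\operatorname{Re}(t^2B')$ in Lemma 4.1, which corresponds to the stress tensor. Without this invariance one expects a linear image of CLE₃. That extension, and the case of domains with boundary, are not proved here. $\blacksquare$
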